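\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\as}{\mathrm{as}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[2]{\medskip\noindent\textit{Step \textup{#1.} #2}.\par\smallskip}

\begin{document}
\title{On almost sure martingale approximation\\ and a question of Kipnis and Varadhan}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gordin and Peligrad characterized the stationary processes whose partial sums admit a maximal martingale approximation in quadratic mean. We give the corresponding criterion for an approximation that also holds almost surely, conditionally on the past. Our main result is that, for Markov chains satisfying the sector condition, both criteria are equivalent to linear boundedness of the variance. In particular, the functional central limit theorem for reversible chains holds from almost every starting point with no additional assumption, which answers a question of Kipnis and Varadhan. The proof rests on a Burkholder-type inequality for additive functionals. Applications include processes in continuous time and the quenched invariance principle for ergodic random conductances under first moment conditions, in every dimension.
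\end{abstract}

\section{Introduction and results}

Our aim is to determine when a martingale approximation that is valid in equilibrium remains valid for a process started at a point.

Let $(\xi_n)_{n\in\mathbb Z}$ be a stationary Markov chain on a measurable space $(S,\mathcal A)$, with marginal law $\pi$ and transition kernel $Q$. Ergodicity is not assumed. We work on the canonical space, with shift $T$, and put $\cF_k=\sigma(\xi_i:i\le k)$ and $\E_0=\E(\cdot\,|\cF_0)$. The law of the chain started at $x$ is $P^x$, with expectation $\E^x$. For a centered $f\in\LL_2(\pi)$ let
\[
X_k=f(\xi_k),\qquad S_n=X_0+\dots+X_{n-1}.
\]
Every centered square-integrable stationary sequence is of this form, the state being its whole past. By a martingale with stationary increments we mean $M_n=\sum_{k<n}D\circ T^k$, where $D\in\LL_2(\cF_1)$ and $\E_0D=0$.

For $Z\in\LL_2$, write $Z_n^*=\max_{k\le n}|\sum_{j<k}Z\circ T^j|$, and set
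\[
\|Z\|_{M^+}=\limsup_{n\to\infty}\frac{\|Z_n^*\|_2}{\sqrt n},\qquad
Y_0^m=\frac1m(Qf+\dots+Q^mf)(\xi_0).
\]
Gordin and Peligrad \cite[Theorem 1]{GP} proved that
\begin{equation}\label{MAX}
\|Y_0^m\|_{M^+}\to0\qquad\text{as }m\to\infty
\end{equation}
if and only if some martingale with stationary increments satisfies
\begin{equation}\label{mean}
\frac1n\,\E\max_{j\le n}(S_j-M_j)^2\to0 .
\end{equation}
From this they obtained the conditional functional central limit theorem, with convergence in $\LL_1$. We study the stronger approximation
\begin{equation}\label{Q}
\frac1n\,\E_0\max_{j\le n}(S_j-M_j)^2\to0\qquad\text{almost surely and in }\LL_1 .
\end{equation}
It leads to the limit theorem started at a point, also called quenched. Let $S_n(t)=S_{[nt]}+(nt-[nt])X_{[nt]}$, and let $W$ be Wiener measure on $C([0,1])$. The quenched theorem asserts that there is a function $\eta\ge0$ such that, for $\pi$-almost every $x$,
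\begin{equation}\label{QFCLT}
\E^x\varphi\bigl(S_n(\cdot)/\sqrt n\bigr)\to\int\varphi\bigl(\sqrt{\eta(x)}\,w\bigr)\,\mathrm dW(w)
\end{equation}
for all continuous $\varphi$ with $\varphi(w)/(1+\|w\|_\infty^2)$ bounded.

In general \eqref{MAX} does not imply \eqref{QFCLT}, as an example of Voln\'y and Woodroofe \cite{VW} shows. Several projective conditions are known to give \eqref{Q} or \eqref{QFCLT}: see Cuny and Merlev\`ede \cite{CM} for the Maxwell--Woodroofe condition, and also \cite{DMP,DM}.

For reversible chains, Kipnis and Varadhan \cite{KV} proved the invariance principle in equilibrium under the condition
\begin{equation}\label{KV}
\int_{-1}^1\frac{\rho_f(\mathrm dt)}{1-t}<\infty,
\end{equation}
where $\rho_f$ is the spectral measure of $f$. This condition says that $\E S_n^2/n$ has a finite limit. In their Remark 1.7 they asked whether the theorem holds from almost every starting point. The question is stated as a conjecture, in discrete and in continuous time, in the survey \cite{Pel}, and to our knowledge it has remained open. Improving on Derriennic and Lin \cite{DL}, Cuny and Peligrad \cite{CP} obtained the quenched central limit theorem, in non-functional form, when the integrand in \eqref{KV} is multiplied by $(\log^+|\log(1-t)|)^2$. Barrera, Peligrad and Peligrad \cite{BPP} treated bounded functionals having a martingale--coboundary representation in $\LL_1$.

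We begin with the general criterion. Define two further seminorms, with values in $[0,\infty]$, by
\[
\|Z\|_{\as}=\Bigl\|\limsup_{n\to\infty}\bigl(n^{-1}\E_0(Z_n^*)^2\bigr)^{1/2}\Bigr\|_2,
\qquad \tn{Z}=\|Z\|_{M^+}+\|Z\|_{\as}.
\]

\begin{theorem}\label{T1}
For any stationary chain and any centered $f\in\LL_2(\pi)$, the following are equivalent:
\begin{itemize}
\item[(a)] some martingale with stationary increments satisfies \eqref{Q};
\item[(b)] $\tn{Y_0^m}\to0$ as $m\to\infty$;
\item[(c)] $\inf_{g\in\LL_2(\pi)}\tn{(f-g+Qg)(\xi_0)}=0$.
\end{itemize}
The martingale is then unique, and \eqref{QFCLT} holds.
\end{theorem}

Theorem \ref{T1} is a fairly direct extension of the argument of \cite{GP}. The real difficulty is to estimate $\|\cdot\|_{\as}$. Let $\langle\cdot,\cdot\rangle$ be the scalar product of $\LL_2(\pi)$, and put
\[
\cE(g,h)=\langle g-Qg,h\rangle,\qquad \cE(g)=\cE(g,g),\qquad
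\|f\|_{-1}=\sup\{\langle f,g\rangle:\cE(g)\le1\}.
\]
The chain satisfies the \emph{sector condition} (see \cite{Var,KLO}) if, for some $K\ge1$,
\begin{equation}\label{sector}
|\cE(g,h)|\le K\sqrt{\cE(g)\cE(h)}\qquad\text{for all }g,h\in\LL_2(\pi).
\end{equation}
On this class the almost sure conclusion requires nothing beyond \eqref{MAX}.

\begin{theorem}\label{T2}
Assume \eqref{sector}. For centered $f\in\LL_2(\pi)$, the following are equivalent:
\begin{itemize}
\item[(i)] $\sup_n\E S_n^2/n<\infty$;
\item[(ii)] $\|f\|_{-1}<\infty$;
\item[(iii)] condition \eqref{MAX} holds;
\item[(iv)] some martingale with stationary increments satisfies \eqref{Q}.
\end{itemize}
Each of these statements implies \eqref{QFCLT}.
\end{theorem}

A reversible chain satisfies \eqref{sector} with $K=1$, and $\|f\|_{-1}^2$ is then the integral in \eqref{KV}. So the question of Kipnis and Varadhan has a positive answer.

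\begin{corollary}\label{CKV}
For a reversible chain, condition \eqref{KV} is necessary and sufficient for \eqref{Q}. In particular, it implies \eqref{QFCLT}.
\end{corollary}

The new implication in Theorem \ref{T2} is (ii)$\Rightarrow$(iv). It follows from a maximal inequality, according to which $S_n$ obeys the same upper bounds as a martingale whose bracket is an integrable additive functional.

\begin{theorem}\label{T3}
Assume \eqref{sector}, and let $f\in\LL_2(\pi)$ with $\|f\|_{-1}<\infty$. There is a function $\Phi\ge0$ with $\int\Phi\,\mathrm d\pi\le C\|f\|_{-1}^2$ such that, for $\pi$-almost every $x$, every stopping time $\tau$ of $(\xi_n)_{n\ge0}$ and every $\alpha>0$,
\begin{equation}\label{BDG}
\E^x\sup_{n\le\tau}|S_n|^\alpha\le c_\alpha\,\E^x\Bigl(\sum_{j<\tau}\Phi(\xi_j)\Bigr)^{\alpha/2}.
\end{equation}
Here $C$ depends only on $K$, and $c_\alpha$ only on $\alpha$.
\end{theorem}

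Taking $\alpha=2$ and $\tau=n$ and integrating in $x$, we recover, up to the constant, the equilibrium inequality of Wu \cite{Wu} that is used in \cite{GP} for reversible chains. Hopf's maximal ergodic inequality gives instead
\[
\pi\Bigl\{x:\ \sup_n\frac1n\E^x\max_{j\le n}S_j^2>t\Bigr\}\le \frac{C\|f\|_{-1}^2}{t}.
\]
Conditional maximal inequalities are also the route to quenched theorems in \cite{CM}. The new point here is the construction of $\Phi$. For each dyadic $r$ we solve the Poisson equation approximately by a function bounded by $r$, and we show that one integrable function dominates the errors at all scales $r$.

Besides the theorem of Gordin and Peligrad, we use the following standard results.
\begin{itemize}
\item Hopf's ergodic theorem \cite{Kr}. If $V\in\LL_1(\cF_0)$, then $n^{-1}\sum_{j<n}\E_0(V\circ T^j)$ converges almost surely and in $\LL_1$.
\item The minimax theorem \cite{Si}. On a product of two nonempty compact convex sets, a function that is affine and continuous in each variable separately satisfies $\min\max=\max\min$.
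\item The invariance principle for martingales started at a point. If $D=d(\xi_0,\xi_1)\in\LL_2$ and $\E_0D=0$, then for almost every $x$ the process $M_n(\cdot)/\sqrt n$ converges in law under $P^x$ to $\sqrt{\eta(x)}$ times a Brownian motion, where $\eta(x)=\lim\E^xM_n^2/n$. This is the Lindeberg theorem \cite[Chapter 4]{HH}, whose hypotheses hold under $P^x$ by Birkhoff's theorem; see \cite[p.~520]{DL}. The same argument applies to square-integrable vector increments whose conditional law, given the past, is a fixed function of the current state.
\end{itemize}

\section{Proof of Theorem \ref{T1}}

\step{1}{Martingales and coboundaries}
If $D\in\LL_2(\cF_1)$ and $\E_0D=0$, then orthogonality, Doob's inequality and Hopf's theorem give
\begin{equation}\label{mart}
\|D\|_2\le\|D\|_{M^+}\le2\|D\|_2,\qquad \|D\|_{\as}\le2\|D\|_2 .
\end{equation}
For $g\in\LL_2(\pi)$ and $a>0$ we have
\[
\max_{0\le k\le n}g^2(\xi_k)\le a^2+\sum_{k=0}^n(g^2\mathbf 1_{|g|>a})(\xi_k).
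\]
Apply Hopf's theorem and let $a\to\infty$. This gives $\tn{g(\xi_0)-g(\xi_1)}=0$. Hence, with $D^g=g(\xi_1)-Qg(\xi_0)$,
\begin{equation}\label{cob}
\tn{(g-Qg)(\xi_0)-D^g}=0 .
\end{equation}
Note also that \eqref{Q} means $\tn{X_0-D}=0$, and that
\begin{equation}\label{Ym}
Y_0^m=(f-g_m+Qg_m)(\xi_0),\qquad\text{where } g_m=\frac1m\sum_{i=1}^m\sum_{j<i}Q^jf .
\end{equation}

\step{2}{Sufficiency}
By \eqref{Ym}, (b) implies (c). Assume (c). By \eqref{cob} there are $h_k\in\LL_2(\pi)$ with $\tn{X_0-D^{h_k}}\to0$. By \eqref{mart}, the sequence $(D^{h_k})$ is Cauchy in $\LL_2$. Its limit $D$ is a martingale difference and a function of $(\xi_0,\xi_1)$, and
\[
\tn{X_0-D}\le\tn{X_0-D^{h_k}}+4\|D^{h_k}-D\|_2\to0 .
\]
This is (a). Uniqueness follows from the first inequality in \eqref{mart}.

\step{3}{Necessity}
Assume (a). Then \eqref{mean} holds, and so does \eqref{MAX}, by \cite{GP}. By \eqref{cob} and \eqref{Ym}, we have $\tn{Y_0^m-(D-D^{g_m})}=0$. Therefore
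\[
\|Y_0^m\|_{\as}\le2\|D-D^{g_m}\|_2\le2\|Y_0^m\|_{M^+}\to0,
\]
which proves (b).

\step{4}{The limit theorem}
Fix a typical $x$. Under $P^x$, the variables $M_n^2/n$ converge in law and their means converge to the mean of the limit. They are therefore uniformly integrable. By Doob's inequality for the submartingale $(|M_j|-a\sqrt n)^+$, so are the variables $\max_{j\le n}M_j^2/n$. Now \eqref{Q} transfers both the convergence in law and the uniform integrability to $S_n(\cdot)/\sqrt n$, and \eqref{QFCLT} follows. \qed

\section{Proofs of Theorems \ref{T3} and \ref{T2}}

In this section $C$ denotes constants that depend only on $K$. Let $Q^*$ be the adjoint of $Q$, so that $Q^*g(\xi_1)=\E(g(\xi_0)|\xi_1)$. Put
\[
\Delta=I-Q^*,\qquad \nabla g=g(\xi_1)-g(\xi_0).
\]
Then $\langle\Delta g,h\rangle=\cE(h,g)$, $\int\Delta g\,\mathrm d\pi=0$ and $\E(\nabla g)^2=2\cE(g)$. In particular,
\begin{equation}\label{L1}
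\cE(u)\le\|\Delta u\|_1\qquad\text{if }0\le u\le1 .
\end{equation}
The indices $r,s$ range over $\DD=\{2^k:k\in\mathbb Z\}$. In Lemmas \ref{overlap} and \ref{energy} they range over an arbitrary finite subset $R$ of $\DD$, on which the constants do not depend. Set
\[
\kappa=\frac1{3K^2+2},\qquad\beta=\log_2(2-\kappa)<1 .
\]
Fix $p\in[2,\infty)$ with $\beta+1/p<1$, and let $q$ be the conjugate exponent.

\step{1}{Functions with bounded overlap}
The Cauchy--Schwarz inequality would give the next lemma with $\beta=1$. The sector condition lowers the exponent. The halving argument in the proof is modelled on the estimates of Gurarii and Gurarii \cite{GG} and James \cite{Ja} for bases of uniformly convex spaces.

\begin{lemma}\label{overlap}
Let $u_r,v_r:S\to[0,1]$. Suppose that $v_r=1$ on $\{u_r>0\}$ and that $\sum_rv_r\le m$, where $m\ge1$. Then
\[
\cE\Bigl(\sum_r ru_r\Bigr)\le Cm^\beta B,\qquad\text{where } B=\sum_rr^2\bigl(\|\Delta u_r\|_1+\|\Delta v_r\|_1\bigr).
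\]
\end{lemma}

\begin{proof}
Let $N_r=\sum_{s\ge r}v_s$. Summing a geometric series gives $\sum_rr^2\|\Delta N_r\|_1\le\frac43B$. By \eqref{L1},
\[
r\sqrt{\cE(N_r)}\le\sum_{s\ge r}\frac rs\,\bigl(s^2\|\Delta v_s\|_1\bigr)^{1/2},
\]
so Young's convolution inequality gives $\sum_rr^2\cE(N_r)\le4B$.

Fix a $C^2$ function $\chi\ge0$ that vanishes outside $(-1,1)$ and satisfies $\sum_{j\in\mathbb Z}\chi(t-j)=1$ for all $t$. Put
\[
u_{r,j}=u_r\,\chi(N_r-j),\qquad U_j=\sum_rru_{r,j},\qquad B_j=\sum_rr^2\|\Delta u_{r,j}\|_1 .
\]
Choose $n$ with $m+1\le2^n\le4m$. Only the indices $0\le j<2^n$ give nonzero functions, and $\sum_jU_j=\sum_rru_r$.

The map $H(a,t)=(a\chi(t-j))_j$, from $[0,1]\times\mathbb R$ to $\ell^1$, has bounded first and second derivatives. Let $w=(u_r,N_r)$. Expand $H(w(\xi_0))$ around $w(\xi_1)$ by Taylor's formula, condition on $\xi_1$, and take $\LL_1$ norms. We get
\[
\sum_j\|\Delta u_{r,j}\|_1\le C\bigl(\|\Delta u_r\|_1+\|\Delta N_r\|_1+\cE(u_r)+\cE(N_r)\bigr).
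\]
Together with \eqref{L1} and the preceding estimates, this yields
\begin{equation}\label{Bj}
\sum_jB_j\le CB .
\end{equation}

If $s>r$, then $N_r\ge N_s+1$ on $\{u_r>0\}$. This has two consequences. First, for fixed $j$, at most two of the functions $u_{r,j}$ are nonzero at a given point. So at most four of the variables $\nabla u_{r,j}$ are nonzero simultaneously, and by \eqref{L1},
\begin{equation}\label{base}
\cE(U_j)\le4\sum_rr^2\cE(u_{r,j})\le4B_j .
\end{equation}
Second,
\begin{equation}\label{disj}
u_{r,j}\,u_{s,k}=0\qquad\text{if }s>r\text{ and }k>j .
\end{equation}
Indeed, at a point where both factors were positive we would have $N_r<j+1$ and $N_s>k-1\ge j$, contradicting $N_r\ge N_s+1$.

For an interval $I$ of integers, let $u_{r,I}$, $U_I$ and $B_I$ be the sums over $j\in I$ of $u_{r,j}$, $U_j$ and $B_j$. Note that $0\le u_{r,I}\le1$. Let $I$ lie to the left of $J$. If $s>r$, then \eqref{disj} gives
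\[
\langle\Delta u_{r,I},u_{s,J}\rangle=-\langle Q^*u_{r,I},u_{s,J}\rangle\le0 .
\]
If $s\le r$, the same scalar product is at most $\|\Delta u_{r,I}\|_1$. Since $\sum_{s\le r}s\le2r$, it follows that $\langle\Delta U_I,U_J\rangle\le2B_I$. Write $a=U_I$ and $b=U_J$. By \eqref{sector},
\[
\cE(a)-2B_I\le\langle\Delta a,a-b\rangle\le\tfrac12\cE(a)+\tfrac12K^2\cE(a-b).
\]
Thus $\cE(a)\le K^2\cE(a-b)+4B_I$, and
\[
\cE(a)+\cE(b)\le3\cE(a)+2\cE(a-b)\le\kappa^{-1}\cE(a-b)+12B_I .
\]
The parallelogram law now gives
\[
\cE(a+b)=2\cE(a)+2\cE(b)-\cE(a-b)\le(2-\kappa)\bigl(\cE(a)+\cE(b)\bigr)+12\kappa B_I .
\]

Let $e_l$ be the sum of $\cE(U_I)$ over the dyadic intervals $I\subset[0,2^n)$ of length $2^l$. By \eqref{Bj}, \eqref{base} and the last inequality, $e_0\le CB$ and $e_{l+1}\le(2-\kappa)e_l+CB$. Since $2-\kappa\ge9/5$, we conclude that $e_n\le C(2-\kappa)^nB\le Cm^\beta B$.
\end{proof}

\step{2}{Two energy inequalities}
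Call a family $\phi=(\phi_r)_{r\in R}$ of functions on $S$ \emph{admissible} if $\sum_r|\phi_r|\le1$, and put
\[
\Lambda(\phi)=\int\Bigl(\sum_r|r^2\Delta\phi_r|^q\Bigr)^{1/q}\mathrm d\pi .
\]

\begin{lemma}\label{energy}
If $\phi$ is admissible and $\sum_r|g_r|^p\le1$, then
\begin{align}
\cE\Bigl(\sum_rr\phi_r\Bigr)&\le C\Lambda(\phi),\label{en1}\\
\E\Bigl(\sum_rr\,|g_r(\xi_1)|\,|\nabla\phi_r|\Bigr)^2&\le C\Lambda(\phi).\label{en2}
\end{align}
\end{lemma}

\begin{proof}
We use dyadic truncations, as in Maz'ya's capacitary inequality \cite{Ma}. Write $\Lambda=\Lambda(\phi)$, and let $t>0$. Since $Q^*$ preserves order and constants,
\[
\Delta(\phi_r-t)^+\le\mathbf 1_{\{\phi_r>t\}}\Delta\phi_r .
\]
The left side has integral zero, so $\|\Delta(\phi_r-t)^+\|_1\le2\int_{\{\phi_r>t\}}|\Delta\phi_r|\,\mathrm d\pi$. At any point, at most $1/t$ of the $\phi_r$ exceed $t$. H\"older's inequality therefore gives
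\[
\sum_rr^2\|\Delta(\phi_r-t)^+\|_1\le2t^{-1/p}\Lambda .
\]
For $i\ge1$, define
\[
u_r^i=2^i\bigl[(\phi_r-2^{-i})^+-(\phi_r-2^{1-i})^+\bigr].
\]
These functions take values in $[0,1]$, and $\phi_r^+=\sum_{i\ge1}2^{-i}u_r^i$, with uniform convergence. Moreover, $u_r^{i+1}=1$ on $\{u_r^i>0\}$. At any point, at most $2^i$ of the $u_r^i$ are nonzero. Finally,
\begin{equation}\label{layer}
\sum_rr^2\|\Delta u_r^i\|_1\le4\cdot2^{i(1+1/p)}\Lambda .
\end{equation}

Apply Lemma \ref{overlap} with $u_r=u_r^i$, $v_r=u_r^{i+1}$ and $m=2^{i+1}$. It gives $\cE(\sum_rru_r^i)\le C2^{i(1+\beta+1/p)}\Lambda$. Hence
\[
\cE\Bigl(\sum_rr\phi_r^+\Bigr)^{1/2}\le C\sqrt\Lambda\sum_{i\ge1}2^{-i(1-\beta-1/p)/2}\le C\sqrt\Lambda .
\]
The same bound for $-\phi$ completes the proof of \eqref{en1}.

For fixed $i$, at most $2^{i+1}$ of the variables $\nabla u_r^i$ are nonzero simultaneously. By H\"older's inequality, the sum of $g_r(\xi_1)^2$ over the corresponding indices is at most $2^{(i+1)(1-2/p)}$. By the Cauchy--Schwarz inequality, \eqref{L1} and \eqref{layer},
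\[
\E\Bigl(\sum_rr|g_r(\xi_1)||\nabla u_r^i|\Bigr)^2\le C2^{i(1-2/p)}\sum_rr^2\cE(u_r^i)\le C2^{i(2-1/p)}\Lambda .
\]
Take square roots, multiply by $2^{-i}$ and sum over $i$. Doing the same for $-\phi$, we obtain \eqref{en2}.
\end{proof}

\begin{remark}
Lemma \ref{overlap} is not needed for reversible chains, and hence not for Corollary \ref{CKV}. In that case \eqref{en1} follows at once from symmetry:
\[
\cE\Bigl(\sum_rr\phi_r\Bigr)\le2\int\sum_rr^2|\Delta\phi_r|\sum_{s\le r}\frac sr|\phi_s|\,\mathrm d\pi
\le4\int\max_rr^2|\Delta\phi_r|\,\mathrm d\pi\le4\Lambda(\phi).
\]
\end{remark}

\step{3}{Duality}

\begin{lemma}\label{dual}
Let $b_r\in\LL_2(\pi)$, $r\in\DD$. Suppose that $\sum_{r\in R}\langle b_r,\phi_r\rangle\le A\sqrt{\Lambda(\phi)}$ for every finite $R$ and every admissible $\phi$. Then there are functions $g_r$, $r\in\DD$, such that
\[
\sum_r|g_r|^p\le1\qquad\text{and}\qquad\int\sup_r|b_r-r^2(I-Q)g_r|\,\mathrm d\pi\le A^2/4 .
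\]
\end{lemma}

\begin{proof}
Give $\LL_2(\pi)$ its weak topology. The set $\mathcal G$ of families $(g_r)_{r\in\DD}$ with $\sum_r|g_r|^p\le1$ is convex and compact in the product topology. For finite $R$, so is the set of admissible $\phi$. On the product of these two sets, consider
\[
\Psi(g,\phi)=\sum_{r\in R}\langle b_r-r^2(I-Q)g_r,\phi_r\rangle .
\]
By pointwise duality of $\ell^p$ and $\ell^q$,
\[
\min_g\Psi(g,\phi)=\sum_{r\in R}\langle b_r,\phi_r\rangle-\Lambda(\phi)\le A\sqrt{\Lambda(\phi)}-\Lambda(\phi)\le A^2/4 .
\]
On the other hand, $\max_\phi\Psi(g,\phi)=\int\max_{r\in R}|b_r-r^2(I-Q)g_r|\,\mathrm d\pi$. By the minimax theorem, the set $\mathcal G_R$ of those $g\in\mathcal G$ for which this integral is at most $A^2/4$ is nonempty. The sets $\mathcal G_R$ are closed and decrease as $R$ increases, so they have a common point. Monotone convergence finishes the proof.
\end{proof}

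\step{4}{Construction of the function $\Phi$}
For bounded $h$, let $\Gamma h(x)=\E^x(\nabla h)^2$.

\begin{lemma}\label{corr}
Under the assumptions of Theorem \ref{T3}, there is $\Phi\ge f^2$ with $\int\Phi\,\mathrm d\pi\le C\|f\|_{-1}^2$ and the following property. For each $r\in\DD$ there are functions $h_r$ and $\psi_r$, with $|h_r|\le r$ and $-4r^2\le\psi_r\le6r^2$, such that $\pi$-almost everywhere
\begin{equation}\label{two}
r\,|f-(I-Q)h_r|\le\Phi\qquad\text{and}\qquad\Gamma h_r\le(Q-I)\psi_r+\Phi .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{en1}, we have $\sum_r\langle rf,\phi_r\rangle\le C\|f\|_{-1}\sqrt{\Lambda(\phi)}$ for admissible $\phi$. Let $(g_r)$ be given by Lemma \ref{dual} with $b_r=rf$, and put $h_r=rg_r$. Then $|h_r|\le r$, and the function
\[
\Phi_1=\sup_rr\,|f-(I-Q)h_r|
\]
has integral at most $C\|f\|_{-1}^2$.

The Riesz representation theorem provides $F=F(\xi_0,\xi_1)$ with $\E F^2\le\|f\|_{-1}^2$ and $\langle f,g\rangle=\E(F\,\nabla g)$ for all $g\in\LL_2(\pi)$. Put
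\[
\Phi_0(x)=\E^xF^2,\qquad\gamma_r(x)=\E^x(F\,\nabla h_r).
\]
Then $2|\gamma_r|\le\frac12\Gamma h_r+2\Phi_0$. Also $\gamma_r\in\LL_2(\pi)$, because $|\gamma_r|\le2r\sqrt{\Phi_0}$. We have the product rule
\[
\nabla(h_r\phi_r)=h_r(\xi_1)\nabla\phi_r+\phi_r(\xi_0)\nabla h_r .
\]
Together with \eqref{en2}, it gives, for admissible $\phi$,
\[
\sum_r\langle h_rf-\gamma_r,\phi_r\rangle=\E\Bigl(F\sum_rr\,g_r(\xi_1)\nabla\phi_r\Bigr)\le C\|f\|_{-1}\sqrt{\Lambda(\phi)} .
\]
Apply Lemma \ref{dual} again, now with $b_r=h_rf-\gamma_r$. We obtain functions $z_r$ with $|z_r|\le r^2$ such that
\[
\Phi_2=\sup_r|h_rf-\gamma_r-(I-Q)z_r|
\]
has integral at most $C\|f\|_{-1}^2$. Now
\begin{align*}
\Gamma h_r&=(Q-I)(h_r^2)+2h_r\,(I-Q)h_r\\
&\le(Q-I)(h_r^2)+2h_rf+2\Phi_1\\
&\le(Q-I)(h_r^2-2z_r)+\tfrac12\Gamma h_r+2(\Phi_0+\Phi_1+\Phi_2).
\end{align*}
So \eqref{two} holds with $\psi_r=2h_r^2-4z_r$ and $\Phi=f^2+4(\Phi_0+\Phi_1+\Phi_2)$. Finally, $\cE(f)\le2\|f\|_2^2$ implies $\|f\|_2^2\le2\|f\|_{-1}^2$, and the bound on $\int\Phi\,\mathrm d\pi$ follows.
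\end{proof}

\step{5}{Proof of Theorem \ref{T3}}
Let $S'$ be the set of starting points from which the chain almost surely never visits a point where $\Phi$ is infinite or where one of the countably many inequalities \eqref{two} fails. By stationarity, $\pi(S')=1$. By the Markov property, a chain started in $S'$ stays in $S'$. Fix $x\in S'$, and put $V_n=\sum_{j<n}\Phi(\xi_j)$.

For $r\in\DD$, let $\tau_r=\inf\{n\ge0:V_{n+1}>r^2\}$. This is a stopping time, and $n\le\tau_r$ if and only if $V_n\le r^2$. Write
\[
S_n=h_r(\xi_0)-h_r(\xi_n)+L_n+\sum_{j<n}\bigl(f-(I-Q)h_r\bigr)(\xi_j),
\]
where $L_n=\sum_{j<n}(h_r(\xi_{j+1})-Qh_r(\xi_j))$ is a martingale. By the first inequality in \eqref{two}, $|S_n|\le3r+|L_n|$ for $n\le\tau_r$. By the second inequality and optional stopping,
\[
\E^xL_{n\wedge\tau_r}^2\le\E^x\sum_{j<n\wedge\tau_r}\Gamma h_r(\xi_j)
\le\E^x\psi_r(\xi_{n\wedge\tau_r})-\psi_r(x)+r^2\le11r^2 .
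\]
Doob's inequality gives $\E^x\sup_{n\le\tau_r}S_n^2\le100r^2$. Given $a>0$, choose $r\in\DD\cap[a,2a)$ to get
\begin{equation}\label{scale}
\E^x\sup\{S_n^2:V_n\le a^2\}\le400a^2\qquad\text{for all }x\in S',\ a>0 .
\end{equation}

We conclude with the good-$\lambda$ method of Burkholder and Gundy; see \cite{Bu}. Let $S^*=\sup_{n\le\tau}|S_n|$. Let $\lambda>0$ and $0<\delta<1$, and put $\sigma=\inf\{n:|S_n|>\lambda\}$. On the event $\{S^*>3\lambda,\ V_\tau\le\delta^2\lambda^2\}$, the time $\sigma$ is finite and at most $\tau$. Also $|S_\sigma|\le2\lambda$ there, because $f^2\le\Phi$. So on this event there is $n>\sigma$ with $|S_n-S_\sigma|>\lambda$ and $V_n-V_\sigma\le\delta^2\lambda^2$. The strong Markov property at $\sigma$ and \eqref{scale} give
\[
P^x(S^*>3\lambda)\le400\delta^2P^x(S^*>\lambda)+P^x\bigl(\sqrt{V_\tau}>\delta\lambda\bigr).
\]
Choose $\delta$ so that $400\delta^2=3^{-\alpha}/2$. Multiply by $\alpha\lambda^{\alpha-1}$ and integrate over $0<\lambda<\ell$. This yields
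\[
\tfrac12\,3^{-\alpha}\,\E^x(S^*\wedge\ell)^\alpha\le\delta^{-\alpha}\,\E^xV_\tau^{\alpha/2}.
\]
Letting $\ell\to\infty$ proves \eqref{BDG}. \qed

\step{6}{Proof of Theorem \ref{T2}}
The implications (iv)$\Rightarrow$(iii)$\Rightarrow$(i) follow from \cite[Theorem 1]{GP}.

The implication (i)$\Rightarrow$(ii) is a standard resolvent argument. For $0<t<1$, let $w_t=\sum_{k\ge0}t^kQ^kf$. Expanding $\E S_n^2$ in covariances gives
\[
\sum_{n\ge1}t^n\,\E S_n^2=\frac t{(1-t)^2}\bigl(2\langle f,w_t\rangle-\|f\|_2^2\bigr).
\]
So (i) implies $A:=\sup_t\langle f,w_t\rangle<\infty$. Since $f=(1-t)w_t+t(I-Q)w_t$, we have $(1-t)\|w_t\|_2^2+t\cE(w_t)\le A$. Hence, for every $g\in\LL_2(\pi)$,
\[
\langle f,g\rangle=(1-t)\langle w_t,g\rangle+t\cE(w_t,g)\le\sqrt{(1-t)A}\,\|g\|_2+K\sqrt{A\,\cE(g)} .
\]
Letting $t\to1$ gives (ii).

Assume (ii). Let $\mathcal H$ be the Hilbert space obtained by completing $\LL_2(\pi)$, modulo null vectors, in the seminorm $\sqrt{\cE}$. By \eqref{sector}, $\cE$ extends to a bounded coercive bilinear form on $\mathcal H$. The Lax--Milgram theorem gives $u\in\mathcal H$ with $\cE(u,h)=\langle f,h\rangle$ for all $h\in\LL_2(\pi)$. Therefore
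\begin{equation}\label{dense}
\inf_{g\in\LL_2(\pi)}\|f-g+Qg\|_{-1}\le K\inf_{g\in\LL_2(\pi)}\sqrt{\cE(u-g)}=0 .
\end{equation}
Now let $b\in\LL_2(\pi)$ with $\|b\|_{-1}<\infty$, and put $Z=b(\xi_0)$. Theorem \ref{T3}, applied to $b$ with $\alpha=2$ and $\tau=n$, gives
\[
\E_0(Z_n^*)^2\le c_2\sum_{j<n}Q^j\Phi(\xi_0),\qquad\int\Phi\,\mathrm d\pi\le C\|b\|_{-1}^2 .
\]
By Hopf's theorem, $\tn{Z}\le C\|b\|_{-1}$. Taking $b=f-g+Qg$ and using \eqref{dense}, we obtain condition (c) of Theorem \ref{T1}. This proves (iv) and \eqref{QFCLT}. \qed

\section{Applications}

\subsection{Application to normal Markov chains}

Let $Q$ be normal, and let $\rho_f$ be the spectral measure of $f$ on the closed unit disk. Under the condition
\begin{equation}\label{GL}
\int\frac{\rho_f(\mathrm dz)}{|1-z|}<\infty,
\end{equation}
Gordin and Peligrad \cite[Section 3.4]{GP} obtained a martingale approximation without the maximum. Derriennic and Lin \cite{DL} showed that \eqref{GL} alone does not give the quenched central limit theorem. It does when the spectrum approaches $1$ nontangentially.

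\begin{proposition}
Let $Q$ be normal, with spectrum contained in $\{z:|1-z|\le K(1-\operatorname{Re}z)\}$ for some $K\ge1$. Then \eqref{GL} implies \eqref{Q} and \eqref{QFCLT}.
\end{proposition}

\begin{proof}
For real $g\in\LL_2(\pi)$ we have $\int|1-z|\,\rho_g(\mathrm dz)\le K\cE(g)$. The spectral theorem and the Cauchy--Schwarz inequality then give \eqref{sector}, as well as $\|f\|_{-1}^2\le K\int|1-z|^{-1}\rho_f(\mathrm dz)$. Apply Theorem \ref{T2}.
\end{proof}

\subsection{Application to Markov processes in continuous time}

Let $(\zeta_t)$ be a stationary Markov process with right-continuous paths, marginal law $\pi$ and transition semigroup $(P_t)$. For centered $f\in\LL_2(\pi)$, put $I_t=\int_0^tf(\zeta_s)\,\mathrm ds$.

\begin{proposition}
Suppose that $P_1$ satisfies the sector condition, which is the case if the process is reversible. If $\sup_n\E I_n^2/n<\infty$, then for $\pi$-almost every $x$ the process $(I_{nt}/\sqrt n)_{0\le t\le1}$ converges in law under $P^x$ to a multiple of Brownian motion.
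\end{proposition}

\begin{proof}
Let $\tilde f(x)=\E^xI_1$ and $\tilde S_n=\sum_{j<n}\tilde f(\zeta_j)$. Then $I_n-\tilde S_n$ is a martingale for the filtration $\sigma(\zeta_s:s\le n)$, with stationary square-integrable increments. Hence $\sup_n\E\tilde S_n^2/n<\infty$, and Theorem \ref{T2} applies to the chain $(\zeta_n)$. The resulting approximation of $\tilde S_n$ is a martingale for the same filtration. The sum of the two martingales satisfies the invariance principle started at a point. Finally, $\max_{j\le n}\int_j^{j+1}|f(\zeta_s)|\,\mathrm ds=o(\sqrt n)$ almost surely, since these variables are stationary and square integrable.
\end{proof}

The hypothesis on $P_1$ also follows from the usual sector condition on the generator. Suppose that the generator comes from a closed form $\mathfrak e$ satisfying \eqref{sector}. The semigroup is then analytic, and
\[
\langle g-P_1g,h\rangle=\int_0^1\mathfrak e(P_{s/2}g,P^*_{s/2}h)\,\mathrm ds,\qquad
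\int_0^1\mathfrak e(P_{s/2}g)\,\mathrm ds\le\|g\|_2^2-\|P_1g\|_2^2\le2\langle g-P_1g,g\rangle .
\]
The second estimate holds for the adjoint semigroup as well. So $P_1$ satisfies \eqref{sector} with constant $2K$.

\subsection{Application to random walks among random conductances}

Let $\omega_{x,y}=\omega_{y,x}\ge0$, $x,y\in\mathbb Z^d$, be random conductances. Their law $\mathbf P$ is assumed stationary and ergodic under the translations $\theta_z$, and the edges of positive conductance are assumed to connect $\mathbb Z^d$ almost surely. Given $\omega$, the walk $(Z_n)$ starts at $0$ and jumps from $x$ to $y$ with probability proportional to $\omega_{x,y}$. Let $e_1,\dots,e_d$ be the unit vectors.

For nearest-neighbor conductances, the invariance principle in probability with respect to $\omega$ holds under a first moment condition \cite{DFGW}. For $d\le2$, the almost sure version holds when $\omega_{0,e_i}$ and $\omega_{0,e_i}^{-1}$ are integrable; see Biskup \cite{Bi}. For $d\ge3$, Andres, Deuschel and Slowik \cite{ADS} assumed $\omega_{0,e_i}\in\LL_a$ and $\omega_{0,e_i}^{-1}\in\LL_b$ with $1/a+1/b<2/d$. Bella and Sch\"affner \cite{BS} replaced $2/d$ by $2/(d-1)$. Corollary \ref{CKV} allows $a=b=1$ in every dimension, and also allows long jumps.

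\begin{proposition}
Assume that $\mathbf E\sum_z(1+|z|^2)\,\omega_{0,z}<\infty$. Then, for $\mathbf P$-almost every $\omega$, the process $Z_{[nt]}/\sqrt n$ converges in law to a Brownian motion with a nonrandom covariance matrix. This matrix is nondegenerate if $\mathbf E\,\omega_{0,e_i}^{-1}<\infty$ for $i=1,\dots,d$.
\end{proposition}

\begin{proof}
Let $w=\sum_z\omega_{0,z}$ and $\mathrm d\pi=w\,\mathrm d\mathbf P/\mathbf Ew$. The measures $\pi$ and $\mathbf P$ are equivalent, and the environment chain $\xi_n=\theta_{Z_n}\omega$ is reversible and ergodic under $\pi$; see \cite{DFGW,Bi}. In equilibrium, $\E|Z_1|^2<\infty$, and $(\xi_0,\xi_1,Z_1)$ has the same law as $(\xi_1,\xi_0,-Z_1)$.

Fix $v\in\mathbb R^d$ and let $f(\omega)=\E^\omega(v\cdot Z_1)$. Then $f\in\LL_2(\pi)$, and
\[
\langle f,g\rangle=\E\bigl((v\cdot Z_1)\,g(\xi_0)\bigr)=-\tfrac12\E\bigl((v\cdot Z_1)\nabla g\bigr).
\]
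So $f$ is centered and $\|f\|_{-1}<\infty$. By Theorem \ref{T2}, $S_n$ has an approximation \eqref{Q}. Since $v\cdot Z_n-S_n$ is a martingale, $v\cdot Z_n$ is approximated in the same sense by the martingale with increment $v\cdot Z_1-f(\xi_0)+D$. Apply this to each coordinate, and then use the invariance principle for vector martingales. The limiting covariance is nonrandom by ergodicity.

For the last assertion, take $g_m$ as in \eqref{Ym}. We saw in Section 2 that $D^{g_m}\to D$ in $\LL_2$, and $Y_0^m\to0$ in $\LL_2$ by the mean ergodic theorem. Hence $\nabla g_m\to D-f(\xi_0)$ in $\LL_2$, and the limiting variance in direction $v$ is $\lim_m\E(v\cdot Z_1+\nabla g_m)^2$. Since $\mathbf Ew^{-1}<\infty$, we have $g_m\in\LL_1(\mathbf P)$, and so $\mathbf E(g_m\circ\theta_{e_i}-g_m)=0$. By the Cauchy--Schwarz inequality, for each $i$,
\[
\E(v\cdot Z_1+\nabla g_m)^2\ge\frac{\mathbf E\bigl[\omega_{0,e_i}(v\cdot e_i+g_m\circ\theta_{e_i}-g_m)^2\bigr]}{\mathbf Ew}
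\ge\frac{(v\cdot e_i)^2}{\mathbf Ew\;\mathbf E\,\omega_{0,e_i}^{-1}} .
\]
The limiting variance is therefore positive for every $v\ne0$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADS} Andres, S., Deuschel, J.-D. and Slowik, M. (2015). Invariance principle for the random conductance model in a degenerate ergodic environment. \emph{Ann. Probab.} \textbf{43} 1866--1891.
\bibitem{BPP} Barrera, D., Peligrad, C. and Peligrad, M. (2016). On the functional CLT for stationary Markov chains started at a point. \emph{Stochastic Process. Appl.} \textbf{126} 1885--1900.
\bibitem{BS} Bella, P. and Sch\"affner, M. (2020). Quenched invariance principle for random walks among random degenerate conductances. \emph{Ann. Probab.} \textbf{48} 296--316.
\bibitem{Bi} Biskup, M. (2011). Recent progress on the random conductance model. \emph{Probab. Surv.} \textbf{8} 294--373.
\bibitem{Bu} Burkholder, D.L. (1973). Distribution function inequalities for martingales. \emph{Ann. Probab.} \textbf{1} 19--42.
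\bibitem{CM} Cuny, C. and Merlev\`ede, F. (2014). On martingale approximations and the quenched weak invariance principle. \emph{Ann. Probab.} \textbf{42} 760--793.
\bibitem{CP} Cuny, C. and Peligrad, M. (2012). Central limit theorem started at a point for stationary processes and additive functionals of reversible Markov chains. \emph{J. Theoret. Probab.} \textbf{25} 171--188.
\bibitem{DM} Dedecker, J. and Merlev\`ede, F. (2025). Some remarks on Gordin--Lif\v sic's condition for martingale approximations. arXiv:2510.20501.
\bibitem{DMP} Dedecker, J., Merlev\`ede, F. and Peligrad, M. (2014). A quenched weak invariance principle. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{50} 872--898.
\bibitem{DFGW} De Masi, A., Ferrari, P.A., Goldstein, S. and Wick, W.D. (1989). An invariance principle for reversible Markov processes. Applications to random motions in random environments. \emph{J. Statist. Phys.} \textbf{55} 787--855.
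\bibitem{DL} Derriennic, Y. and Lin, M. (2001). The central limit theorem for Markov chains with normal transition operators, started at a point. \emph{Probab. Theory Related Fields} \textbf{119} 508--528.
\bibitem{GP} Gordin, M. and Peligrad, M. (2011). On the functional central limit theorem via martingale approximation. \emph{Bernoulli} \textbf{17} 424--440.
\bibitem{GG} Gurarii, V.I. and Gurarii, N.I. (1971). Bases in uniformly convex and uniformly smooth Banach spaces. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{35} 210--215.
\bibitem{HH} Hall, P. and Heyde, C.C. (1980). \emph{Martingale Limit Theory and Its Application}. Academic Press.
\bibitem{Ja} James, R.C. (1972). Super-reflexive spaces with bases. \emph{Pacific J. Math.} \textbf{41} 409--419.
\bibitem{KV} Kipnis, C. and Varadhan, S.R.S. (1986). Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.} \textbf{104} 1--19.
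\bibitem{KLO} Komorowski, T., Landim, C. and Olla, S. (2012). \emph{Fluctuations in Markov Processes}. Springer.
\bibitem{Kr} Krengel, U. (1985). \emph{Ergodic Theorems}. de Gruyter.
\bibitem{Ma} Maz'ya, V. (2011). \emph{Sobolev Spaces}, 2nd ed. Springer.
\bibitem{Pel} Peligrad, M. (2013). Quenched invariance principles via martingale approximation. arXiv:1304.4580.
\bibitem{Si} Sion, M. (1958). On general minimax theorems. \emph{Pacific J. Math.} \textbf{8} 171--176.
\bibitem{Var} Varadhan, S.R.S. (1995). Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{31} 273--285.
\bibitem{VW} Voln\'y, D. and Woodroofe, M. (2010). An example of non-quenched convergence in the conditional central limit theorem for partial sums of a linear process. In \emph{Dependence in Probability, Analysis and Number Theory}. Kendrick Press.
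\bibitem{Wu} Wu, L. (1999). Forward-backward martingale decomposition and compactness results for additive functionals of stationary ergodic Markov processes. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{35} 121--141.
\end{thebibliography}

\end{document}
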